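\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}
\title{Mobility edge and fractal eigenvectors for the Laplacian of the Erd\H{o}s-R\'enyi graph}
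\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We locate the localization transition of the Laplacian of the Erd\H{o}s-R\'enyi graph with $N$ vertices and mean degree $\frac{\log N}{\log\log N}\lesssim d\le(\log N)^{O(1)}$. It takes place at the two energies $E$ solving $E\log\frac Ed-E+d=\frac{\log N}{\log d}\log\frac{d}{|E-d|}$. On the outer side of each of them, almost all eigenvectors are localized at a single vertex. On the inner side, almost all eigenvectors are spread over $N^{\gamma(E)+o(1)}$ vertices, with an explicit exponent $0<\gamma(E)<1$. The main tool is a Wegner estimate on the scale $N^{-1+o(1)}$, obtained by resampling edges along long embedded lines.
\end{abstract}

\section{Introduction}

\subsection{Introduction}

A sparse Erd\H{o}s-R\'enyi graph contains many vertices whose degree is far from the mean degree $d$. Its Laplacian can be read as a Schr\"odinger operator in which the degrees act as a random potential. For such an operator the central question is to find the mobility edge, the energy that separates localized from extended eigenvectors, and to describe the eigenvectors on both sides.

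For the Laplacian, previous work concerns the center and the two ends of the spectrum. Huang and Landon \cite{HL} proved delocalization and GOE statistics in the bulk for $d\ge N^{c}$. Rivier \cite{Riv} proved a local law and delocalization in the bulk for much sparser graphs, as well as Poisson statistics and localization at the spectral edge. For $d\asymp\log N$, below the connectivity threshold, Ducatez and Rivier \cite{DR} showed that the spectral gap is produced by lines attached to the giant component. They matched the eigenvalues below a small multiple of $d$ with clusters of low degree vertices, and conjectured localization for the lowest eigenvalues. Their error terms are powers of $1/d$, whereas the level spacing at the energies considered here is a power of $1/N$.

For the adjacency matrix, Alt, Ducatez and Knowles found a delocalized and a semilocalized phase \cite{ADK1}, and then proved localization for the $N^{\mu}$ extreme eigenvectors when $\mu<1/24$ \cite{ADK2}. Bulk universality at a random energy holds as soon as $d\to\infty$ \cite{BCHHK}. Eigenvectors living on $N^{\gamma}$ vertices with $0<\gamma<1$ were predicted for that matrix by Tarzia \cite{Tar}, see also \cite[Section 1.1]{ADK2}. Such a nonergodic extended phase is known for the Rosenzweig-Porter model \cite{KKCA,SW}, and a mobility edge is known for the Anderson model on random regular graphs of large degree \cite{LL}. In these two models the potential is independent of the hopping terms.

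In this paper we determine the mobility edge of the Laplacian and the fractal dimension of its eigenvectors, in a range of $d$ that contains all the regimes of \cite{DR}. The results hold for all but a vanishing fraction of the eigenvectors in each short energy window, even though such a window contains only a vanishing fraction of the spectrum.

\subsection{Model}

Let $\G$ be the random graph on $[N]=\{1,\dots,N\}$ in which every edge is present independently with probability $d/N$. We write $A$ for its adjacency matrix, $D_x$ for the degree of $x$, $B_r(x)$ for the ball of radius $r$ around $x$, and
\[
L=D-A=\sum_{\{x,y\}\text{ edge}}(1_x-1_y)(1_x-1_y)^*
\]
for its Laplacian. An event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$. We fix an arbitrarily small $\kappa\in(0,1)$ and assume
\begin{equation}\label{eq:d}
\kappa\frac{\log N}{\log\log N}\le d\le(\log N)^{1/\kappa}.
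\end{equation}
The typical distance in the graph is $\ell=\log N/\log d$. With $h(\alpha)=\alpha\log\alpha-\alpha+1$, we define for an energy $E>0$, $E\neq d$,
\[
I(E)=d\,h(E/d),\qquad J(E)=\ell\log_+\frac{d}{|E-d|},\qquad \gamma(E)=1-\frac{I(E)}{\max\{I(E),J(E)\}}.
\]
About $Ne^{-I(E)}$ vertices have degree close to $E$. We consider energies $E=E_N$ such that
\begin{equation}\label{eq:E}
E\ge\kappa d,\qquad \kappa\ell\le I(E)\le(1-\kappa)\log N .
\end{equation}
Since $\kappa$ is arbitrary, this leaves out the energies $o(d)$, the $N^{o(1)}$ extreme eigenvalues, and a central region in which $\gamma=1-o(1)$. Finally we set $W=\sqrt d\,\ell^{1/4}$, which is $o(|E-d|)$ under \eqref{eq:E}.

\subsection{Main results}

\begin{thm}\label{thm:1}
There is $c=c(\kappa)>0$ such that under \eqref{eq:d} and \eqref{eq:E} the following holds with high probability. The interval $[E-W,E+W]$ contains $Ne^{-I(E)+o(\ell)}$ eigenvalues of $L$. In every orthonormal eigenbasis, all but a fraction $e^{-c\ell}$ of the eigenvectors $u$ with eigenvalue in this interval have the following properties.
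\begin{enumerate}
\item (Fractal dimension) We have
\begin{equation}\label{eq:sup}
\|u\|_\infty^2\le N^{-\gamma(E)+\kappa},
\end{equation}
and there is a set $\cS\subset[N]$ such that
\begin{equation}\label{eq:supp}
|\cS|\le N^{\gamma(E)+\kappa},\qquad\|u|_{\cS^c}\|_2\le2\ell^{-1/5}.
\end{equation}
\item (Localization) If $I(E)\ge(1+\kappa)J(E)$, there is a vertex $y$ such that
\begin{equation}\label{eq:loc}
\|u|_{B_r(y)^c}\|_2\le\ell^{-(r+1)/5}+e^{-c\ell}\qquad\text{for all integers }r\ge0.
\end{equation}
In particular $|u(y)|=1-o(1)$.
\end{enumerate}
\end{thm}

The first item gives $\sum_x|u(x)|^{2q}=N^{-(q-1)\gamma(E)+o(1)}$ for every $q>1$. As $E$ moves away from $d$, the function $I$ increases and $J$ decreases. The equation $I=J$ therefore defines one mobility edge on each side of $d$. Here is what the theorem says in three regimes.
\begin{itemize}
\item For $d=\beta\log N/\log\log N$ the transition is visible on the macroscopic scale $E=\alpha d$. For $0<\alpha<2$, $\alpha\ne1$,
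\[
\gamma(\alpha d)\longrightarrow\Bigl(1-\frac{\beta h(\alpha)}{\log(1/|1-\alpha|)}\Bigr)_+ ,
\]
and for $\alpha\ge2$ there is localization whatever the value of $\beta$.
\item For $d=b\log N$ there is localization at $E=\alpha d$ for every fixed $\alpha>0$ with $0<bh(\alpha)<1$. In the regimes of \cite{DR} this includes all $\alpha\in(0,1)$. The mobility edges are at $d\pm(1+o(1))\Delta_c$, where
\[
\Delta_c=d\sqrt{\frac{\log\log\log N}{b\log\log N}} .
\]
\item For $d=(\log N)^a$ with $a>1$ they are at $d\pm(1+o(1))\Delta_c$, where $\Delta_c=\sqrt{(1-1/a)\,d\log N}$.
\end{itemize}
In the last two cases $\gamma(d\pm t\Delta_c)\to(1-t^2)_+$ for fixed $t>0$.

On the way we prove a Wegner estimate far below the level spacing $e^{I(E)}/N$, although the disorder is purely discrete.

\begin{thm}\label{thm:wegner}
There is $C=C(\kappa)$ such that under \eqref{eq:d} and \eqref{eq:E}, for $N$ large and $N^{-1}e^{10\ell^{3/4}}\le\eta\le e^{-\ell^{3/4}}$, the expected number of eigenvalues of $L$ in $[E-\eta,E+\eta]$ is at most $N\eta\,e^{-I(E)+C\ell^{4/5}}$.
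\end{thm}

The equation $I=J$ has a simple meaning. At energy $E$ a wave is damped by a factor $|E-d|$ at each vertex of ordinary degree. For $|E-d|<d$, two typical vertices of degree close to $E$ are therefore coupled with amplitude $|E-d|^{-\ell}=e^{J}/N$. They hybridize when this exceeds the level spacing $e^{I}/N$. This is Mott's criterion, as in \cite{ADK2,Tar}, and a finite volume form of the resonant delocalization of Aizenman and Warzel \cite{AW}.

Our proof of localization adapts the moment method of Aizenman and Molchanov \cite{AM}, with an exponent larger than one. The spectral averaging that this method requires comes from edges at many different distances from a vertex, which act on the self-energy of that vertex like the digits of a number. Distant randomness was used for anticoncentration in \cite{ADK2,Imb}, and monotone families of Bernoulli variables in \cite{BK,AGKW}. For delocalization we bound the imaginary part of the self-energy from below, as is done in the bulk in \cite{BCHHK}. The sharp exponent comes from a version of the $\ell^p$ restricted isometry property of expanders \cite{BGIKS,AGR,GMM}.

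\section{Proof of Theorem \ref{thm:1}}

\subsection{Notations}

We always assume \eqref{eq:d} and \eqref{eq:E}, and that $N$ is large. The constants $c,C>0$ depend only on $\kappa$, and all estimates are uniform in the other parameters. An event has \emph{very high probability} if its complement has probability $O(N^{-K})$ for every fixed $K$. We write $X\prec Y$ for $X\le e^{C\ell^{4/5}}Y$, and $\|\cdot\|=\|\cdot\|_2$. We drop the argument of $I,J,\gamma$ when it is $E$. Let
\begin{gather*}
\epsilon=\kappa^2/100,\qquad\Delta=\min\{|E-d|,d\},\qquad\Lambda=\lceil\log\log N\rceil^2,\\
k=\lfloor\ell^{1/2}\rfloor,\qquad M=2^{\lceil\ell^{1/3}\rceil},\qquad R=e^{\ell^{1/2}},\qquad\delta=e^{-\ell^{3/4}}.
\end{gather*}
In the list $\Lambda,d,M,R,\delta^{-1},e^{c\ell},N$, each term exceeds every fixed power of the previous one. Also $\delta^k$ is smaller than every fixed power of $1/N$.

We have $\ell\asymp\log N/\log\log N$, $d\ge c\ell$ and $J=\ell\log(d/\Delta)$. The bounds $c\min\{x^2,|x|\}\le h(1+x)\le x^2$ give
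\begin{equation}\label{eq:Delta}
c\sqrt{d\ell}\le\Delta\le|E-d|\le\sqrt d\,\ell^{1/2+o(1)}.
\end{equation}
In particular $\Delta\ge c\ell$ and $W\le C\ell^{-1/4}\Delta$. As the derivative of $I$ is $\log(E/d)$, it follows that
\begin{equation}\label{eq:slow}
|I(E')-I|+|J(E')-J|\le\ell^{4/5}\qquad\text{for }|E'-E|\le3W .
\end{equation}
We use the two sets of vertices
\[
\cV=\{x:|D_x-E|\le W\}\quad\subset\quad\cW=\{x:|D_x-d|>\epsilon^2\Delta\}.
\]

\begin{defn}
For a property of unit vectors and $\eta>0$, let $\cN_{\rm fail}(\eta)$ be the number of eigenvectors with eigenvalue in $[E-\eta,E+\eta]$ that do not have the property, maximized over all orthonormal eigenbases of $L$. The property is \emph{typical at $E$} if there is a deterministic $\eta\in[N^{-1},1]$ with
\[
\E\,\cN_{\rm fail}(\eta)\le N\eta\,e^{-I-c\ell}.
\]
\end{defn}

The right-hand side is at least $N^{-2}$. To check this bound we may thus restrict to any event of very high probability.

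\subsection{Proof of Theorem \ref{thm:1}}

\begin{prop}\label{prop:count}
With high probability $[E-W,E+W]$ contains $Ne^{-I+O(\ell^{4/5})}$ eigenvalues.
\end{prop}

\begin{prop}\label{prop:loc}
Property \eqref{eq:supp} is typical at $E$. If $I\ge(1+\kappa)J$, so is property \eqref{eq:loc}.
\end{prop}

\begin{prop}\label{prop:deloc}
Property \eqref{eq:sup} is typical at $E$.
\end{prop}

Proposition \ref{prop:count} is proved in Section \ref{sec:proba}. Sections \ref{sec:lp} to \ref{sec:avg} develop the tools for Propositions \ref{prop:loc} and \ref{prop:deloc}, whose proofs are in Sections \ref{sec:loc} and \ref{sec:deloc}.

\begin{proof}[Proof of Theorem \ref{thm:1}]
By \eqref{eq:slow}, every $E'\in[E-W,E+W]$ satisfies \eqref{eq:E} with $\kappa/2$ in place of $\kappa$, and $\gamma(E')=\gamma+o(1)$. If $I\ge(1+\kappa)J$, then also $I(E')\ge(1+\kappa/2)J(E')$. Fix one of the properties and apply Proposition \ref{prop:loc} or \ref{prop:deloc} at each $E'$, with $\kappa/2$. This gives a radius $\eta(E')$. From the intervals $(E'-\eta(E'),E'+\eta(E'))$ extract a minimal finite cover of $[E-W,E+W]$. No point lies in three of its intervals, so their radii add up to at most $3W$. The expected number of eigenvectors in the window that fail the property is therefore $\prec Ne^{-I-c\ell}$. Markov's inequality and Proposition \ref{prop:count} give the theorem, with a smaller $c$.
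\end{proof}

\section{Probability estimates, proof of Proposition \ref{prop:count}}\label{sec:proba}

\begin{prop}\label{prop:Xi}
The event $\Xi$ on which the following statements hold has very high probability.
\begin{enumerate}
\item\label{it:deg} $\max_xD_x\le\Lambda d$ and $\|A-\E A\|\le\Lambda\sqrt d$.
\item\label{it:W} $|\cW|\le Ne^{-c\ell}$, and every vertex has at most $\Lambda$ neighbors in $\cW$.
\item\label{it:exp} For every $S\subset[N]$ with $|S|\le N/d^4$, we have $\sum_{x}((A1_S)(x)-1)_+\le\Lambda|S|$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $\Lambda\ell/\log N\to\infty$. Item \ref{it:deg} follows from Chernoff's bound and Lemma \ref{lem:norm}.

For item \ref{it:W}, fix a set $Q$ of $\Lambda$ vertices and a vertex $x\notin Q$. The numbers of edges from the vertices of $Q$ to the complement of $Q\cup\{x\}$ are independent. If $Q\subset\cW$, each of them differs from $d$ by at least $\epsilon^2\Delta/2$. By \eqref{eq:Delta} and Chernoff's bound this has probability at most $e^{-c\ell\Lambda}$, independently of the edges at $x$. Hence some vertex has $\Lambda$ neighbors in $\cW$ with probability at most $Nd^\Lambda e^{-c\ell\Lambda}$. Also $\E\binom{|\cW|}{\Lambda}\le\binom N\Lambda e^{-c\ell\Lambda}$, and Markov's inequality bounds $|\cW|$.

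For item \ref{it:exp}, let $s=|S|\geq1$ and $t=(N/s)^{1/4}$, and call the sum $Y$. The vertices of $S$ contribute at most $2e(S)$, where $e(S)$ is the number of edges inside $S$, and $\E t^{2e(S)}\le\exp(t^2s^2d/N)$. The variables $(A1_S)(x)$ for $x\notin S$ are binomial, independent of each other and of $e(S)$. Since $tsd/N\le1$,
\[
\E\,t^{((A1_S)(x)-1)_+}\le1+\sum_{j\ge2}\frac{t^{j-1}(sd/N)^j}{j!}\le1+t(sd/N)^2 .
\]
Using $s/N\le d^{-4}$ we get $\E t^Y\le e^{2s}$. Some set of size $s$ thus violates item \ref{it:exp} with probability at most $(eN/s)^se^{2s}(s/N)^{\Lambda s/4}\le(s/N)^{\Lambda s/5}\le N^{-\Lambda/5}$. We sum over $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
On $\Xi$, the matrix $L-D$ is the sum of a matrix of rank one and a matrix of norm at most $2\Lambda\sqrt d=o(W)$. By Weyl's inequalities the number of eigenvalues in the window lies between $|\{x:|D_x-E|\le W/2\}|-2$ and $|\{x:|D_x-E|\le2W\}|+2$. Stirling's formula and \eqref{eq:slow} give
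\begin{equation}\label{eq:degree}
\P(D_x=j)=e^{-I(j)+O(\log d)}=e^{-I+O(\ell^{4/5})}\qquad\text{for }|j-E|\le2W.
\end{equation}
The upper bound follows from Markov's inequality. For the lower bound take $j=\lfloor E\rfloor$. Conditioning on the edge $\{1,2\}$ shows that $\P(D_1=D_2=j)\le(1+o(1))\P(D_1=j)^2$. As $Ne^{-I}\ge N^\kappa$, Chebyshev's inequality concludes.
\end{proof}

The same comparison with $D$, together with item \ref{it:W}, shows that on $\Xi$
\begin{equation}\label{eq:few}
L\text{ has at most }Ne^{-c\ell}\text{ eigenvalues in }[E-\Delta/2,E+\Delta/2].
\end{equation}

\section{Two \texorpdfstring{$\ell^p$}{lp} inequalities}\label{sec:lp}

This section is deterministic, on the event $\Xi$. Approximate eigenvectors change behavior at the exponent $p$ given by $d^{1/p}=\Delta$. Above it their $\ell^p$ norm is controlled by the entries on $\cV$, and below it by the typical entries.

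For $1<p\le2$ we write $\theta=1-1/p$. We define $p_+$ and, when $J>I$, also $p_-$ by
\[
\frac d\Delta\Bigl(\frac{9\Lambda^2}{d}\Bigr)^{\theta_+}=e^{-\epsilon},\qquad\qquad d^{1/p_-}=e^{\epsilon}\Delta .
\]
Since $\Delta\ge d^{1/2+c}$ by \eqref{eq:Delta}, we have
\begin{equation}\label{eq:theta}
\theta_+\log N=(1+o(1))(J+\epsilon\ell),\qquad\theta_-\log N=J-\epsilon\ell,\qquad0<\theta_\pm\le\tfrac12-c .
\end{equation}
Let $\chi$ be the coordinate projection onto $\cW$. The matrix $\chi A$ has column sums at most $\Lambda$ and row sums at most $\Lambda d$. By interpolation,
\begin{equation}\label{eq:blocks}
\|\chi A\|_{p\to p}\le\Lambda d^{\theta}\le\Lambda\sqrt d,\qquad\|A\chi\|_{p\to p}\le\Lambda d^{1/p}.
\end{equation}

\begin{prop}\label{prop:upper}
On $\Xi$, let $f\in\mathbb C^N$, $|z-E|\le1$ and $\phi=(L-z)f$. Then
\begin{align}
\|f|_{\cV^c}\|&\le\frac CW\bigl(\Lambda\sqrt d\,\|f|_\cV\|+\|\phi\|\bigr),\label{eq:l2}\\
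\|f\|_{p_+}&\le C\Lambda\bigl(\|f|_\cV\|_{p_+}+\|\phi\|_{p_+}\bigr).\label{eq:lp}
\end{align}
In particular, a unit eigenvector $u$ with eigenvalue in $[E-1,E+1]$ satisfies $\|u|_{\cV^c}\|\le\ell^{-1/5}$.
\end{prop}

\begin{proof}
Let $p\in\{p_+,2\}$. We first show that
\begin{equation}\label{eq:inverse}
\bigl\|(L|_{\cW^c}-z)^{-1}\bigr\|_{p\to p}\le C/\Delta .
\end{equation}
Let $A_0$ and $D_0$ be the adjacency and degree matrices of the graph induced on $\cW^c$. The diagonal entries of $D_0$ are within $2\epsilon^2\Delta$ of $d$. The stochastic matrix $Q=D_0^{-1}A_0$ is reversible for the probability measure $\pi$ proportional to $D_0$. Operator norms on $L^p(\pi)$ and on $\ell^p$ agree up to a factor $2$, and we work with the former. Let $\Pi$ be the orthogonal projection onto the constants in $L^2(\pi)$.

The matrix $D_0^{-1/2}A_0D_0^{-1/2}$ is within $3\Lambda/\sqrt d$ of a nonnegative matrix of rank one. So $Q^j(1-\Pi)$ has norm at most $(3\Lambda/\sqrt d)^j$ on $L^2(\pi)$, and it has norm at most $2$ on $L^1(\pi)$. By the Riesz-Thorin theorem its norm on $L^p(\pi)$ is at most $2(9\Lambda^2/d)^{\theta j}\le2(e^{-\epsilon}\Delta/d)^j$. Put $g=1/(d-E)$, so that $|g|\le1/\Delta$ and $|1-gd|\ge\kappa$. Then
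\[
(1-gdQ)^{-1}=\frac{\Pi}{1-gd}+\sum_{j\ge0}(gd)^jQ^j(1-\Pi)
\]
has norm at most $5/\epsilon$. Moreover
\[
g(L|_{\cW^c}-z)=(1-gdQ)+g(D|_{\cW^c}-d+E-z)-g(D_0-d)Q,
\]
and the last two terms have total norm at most $4\epsilon^2$. A Neumann series gives \eqref{eq:inverse}.

Now read the equation $(L-z)f=\phi$ on $\cW^c$ and on $\cW\setminus\cV$. With \eqref{eq:blocks} and \eqref{eq:inverse} we obtain
\[
\|f|_{\cW^c}\|_p\le\frac C\Delta\bigl(\Lambda d^{1/p}\|f|_\cW\|_p+\|\phi\|_p\bigr),\qquad
\|f|_{\cW\setminus\cV}\|_p\le\frac2W\bigl(\Lambda\sqrt d\,\|f\|_p+\|\phi\|_p\bigr).
\]
Both claims follow, because $d^{1/p}\le\Delta$, $W\le\Delta$ and $\Lambda^2\sqrt d/W=\Lambda^2\ell^{-1/4}\to0$.
\end{proof}

\begin{prop}\label{prop:lower}
Suppose $J>I$ and let $p=p_-$. For $f\in\mathbb C^N$ let $f^*$ be the $\lfloor N/d^4\rfloor$-th largest of the numbers $|f(x)|$. On $\Xi$,
\[
\|f\|_p\le d^2N^{1/p}f^*+\|(L-E)f\|_p .
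\]
\end{prop}

\begin{proof}
Here $\Delta=|E-d|<d$. Let $v$ be the restriction of $f$ to its $\lfloor N/d^4\rfloor$ largest entries. We have $\|f-v\|_p\le N^{1/p}f^*$ and $\|L-E\|_{p\to p}\le d^2-1$, so it is enough to prove $\|v\|_p\le\|(L-E)v\|_p$. Suppose for a contradiction that, after normalization, $\|v\|_p=1>\|(L-E)v\|_p$.

Order the support of $v$ by decreasing $|v(y)|$, and keep only the columns of $A$ indexed by this support. Split this matrix as $A'+A''$, where $A'$ contains the first nonzero entry of each row. Let $c_y$ be the column sums of $A''$. By item \ref{it:exp} of Proposition \ref{prop:Xi}, the first $j$ of them add up to at most $\Lambda j$ for every $j$. Summation by parts gives $\sum_yc_y|v(y)|^p\le\Lambda$. H\"older's inequality in each row then gives $\|A''v\|_p\le\Lambda d^{\theta}=o(\Delta)$. Since $A'$ has at most one nonzero entry in each row,
\[
\|(A'v)|_{\cW^c}\|_p^p\ge\sum_y(D_y-\Lambda-c_y)|v(y)|^p\ge\sum_yD_y|v(y)|^p-2\Lambda .
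\]
On the other hand $A'v=(D-E)v-(L-E)v-A''v$, so that
\[
\|(A'v)|_{\cW^c}\|_p\le(1+\epsilon^2)\Delta\|v|_{\cW^c}\|_p+o(\Delta).
\]
By \eqref{eq:blocks} we also have $\|v|_{\cW\setminus\cV}\|_p\le(1+\Lambda\sqrt d)/W=o(1)$. The degrees are at least $(1-\epsilon^2)d$ on $\cW^c$ and at least $\kappa d/2$ on $\cV$. Put $a=\|v|_{\cW^c}\|_p^p$ and divide by $d=e^{\epsilon p}\Delta^p$. We find
\[
(1-\epsilon^2)a+\frac\kappa2(1-a)\le\bigl((1+\epsilon^2)e^{-\epsilon}\bigr)^pa+o(1)\le\Bigl(1-\frac\epsilon2\Bigr)a+o(1).
\]
This is impossible for $a\in[0,1]$.
\end{proof}

\section{The Green function along an embedded tree}\label{sec:tree}

From now on
\begin{equation}\label{eq:eta}
z=E+i\eta,\qquad\delta^{-10}N^{-1}\le\eta\le\delta .
\end{equation}
Let $G=(L-z)^{-1}$ and $G_x=G1_x$. Let $P$ be the spectral projection of $L$ onto $[E-\eta,E+\eta]$ and $\cN(\eta)$ its rank. By the spectral theorem,
\begin{equation}\label{eq:ward}
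\eta\|G_x\|^2=\im G_{xx},\qquad P_{xx}\le2\eta\im G_{xx}.
\end{equation}
We fix a vertex $y$ and put $\psi=G_y/G_{yy}$ and $\sigma=\delta^{-3}N^{-1/2}\|\psi\|$. Then $\psi(y)=1$, and $|\psi(x)|\le\sigma$ for all but $\delta^6N$ vertices $x$. From \eqref{eq:eta} and \eqref{eq:ward},
\begin{equation}\label{eq:sigma}
\eta\|\psi\|^2\le|G_{yy}|^{-1},\qquad\sigma\le\delta^2|G_{yy}|^{-1/2}.
\end{equation}
The only a priori information that we use about the spectrum is a bound on
\[
\Phi=\frac1N\sum_{\lambda\in\Spec(L),\ |\lambda-E|\le\Delta/2}\frac1{|\lambda-z|},
\]
where eigenvalues are counted with multiplicity. This quantity is stable. Suppose that we change edges inside a set of at most $R$ vertices, and possibly delete those of its vertices that become isolated. By interlacing, the number of eigenvalues in any interval changes by at most $2R$. Integrating over the level sets of $|\lambda-z|^{-1}$, we see that
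\begin{equation}\label{eq:stable}
\cN(\eta)\text{ changes by at most }2R,\qquad\Phi\text{ changes by at most }2R/(N\eta)\le2R\delta^{10}.
\end{equation}

Let $\T$ be the rooted tree in which the vertices of depth less than $h_0=2\log_2M$ have two successors, the other vertices of depth less than $\lceil\ell\rceil$ have one, and those of depth $\lceil\ell\rceil$ have none. It is a binary tree continued by $M^2$ lines, and $|\T|\le2\ell M^2$. To embed it in a canonical way, we give every vertex of $\G$ its own uniformly random ordering of $[N]$, independently of everything else.

\begin{defn}\label{def:branch}
Let $b$ be a neighbor of $y$. Send the root of $\T$ to $b$, and call $y$ the predecessor of $b$. If a vertex of $\T$ has been sent to $v$, send its successors to the first neighbors of $v$, in the ordering of $v$, other than the predecessor of $v$. Suppose that this defines an injective map, that its image $T$ avoids $\cW\cup\{y\}$, and that the edges meeting $T$ form a tree. Then we call $T$ a \emph{branch} at $y$. The neighbors of $v\in T$ outside $T\cup\{y\}$ are the \emph{anchors} of $v$. We set
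\[
w_v=\prod_{x\le v}\frac1{D_x-E},
\]
the product being over the path from $b$ to $v$, both included. The branch is \emph{regular} if for every $v\in T$ there is a real number $\omega_v$ with $\Lambda^{-1}\le\omega_v/w_v\le\Lambda$ and
\begin{equation}\label{eq:regular}
|\psi(v)-\omega_v|\le\frac{|\omega_v|}{100}+\sigma,\qquad|\psi(a)|\le\frac{|\omega_v|}{100}+\sigma\quad\text{for all anchors $a$ of $v$}.
\end{equation}
\end{defn}

On a branch, \eqref{eq:Delta} gives $d\le(D_x-E)^2\le d^3$. Hence
\begin{equation}\label{eq:w}
w_v^2\ge\delta^{1/2}\text{ at depth }h_0,\qquad w_v^2\le1/N\text{ at depth }\lceil\ell\rceil.
\end{equation}
These bounds remain true if the degrees are changed by one.

\begin{defn}
For $\tau>0$, the graph is \emph{$\tau$-rich} if for every subspace $V\subset\mathbb C^N$ of dimension at most $\delta^{-5}$, at least $\lfloor N/d^4\rfloor$ vertices $a$ satisfy $\dist(G_a,V)>\tau$.
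\end{defn}

\begin{prop}\label{prop:branch}
Fix $z$, $y$ and $\tau$. With very high probability, if $\Phi\le\delta^4$ and $D_y\ge E/3$, then:
\begin{enumerate}
\item\label{it:b1} there is a regular branch at $y$;
\item\label{it:b2} all but $8k$ neighbors $a$ of $y$ satisfy $|\psi(a)|\le1+\sigma$;
\item\label{it:b3} if $\G$ is $\tau$-rich, then $\|\psi\|\ge\delta^4\min\{\tau,\sqrt N\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: exploration.} To explore a vertex $v$ means to reveal its ordering and all its edges. A vertex is \emph{seen} once it is explored or adjacent to an explored vertex. An edge newly revealed at $v$ is a \emph{surplus edge} if its other endpoint was already seen. Otherwise that endpoint is a \emph{child} of $v$. An explored vertex $v\ne y$ is \emph{atypical} if its number of children differs from $d$ by more than $\epsilon^2\Delta/2$. A neighbor $b$ of $y$ is \emph{spoiled} if $b$ or one of its descendants is atypical or is an endpoint of a surplus edge.

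We explore $y$. Then, for each of its first $5k$ neighbors $b$ in turn, we explore the vertices prescribed by Definition \ref{def:branch}, and we give up on $b$ as soon as it is spoiled. We abort if we meet a degree larger than $\Lambda d$, which does not happen on $\Xi$. Until then at most $R$ vertices are seen. There are $k$ surplus edges with probability at most $(R^2d/N)^k$, and $k$ atypical vertices with probability at most $(Re^{-c\ell})^k$. We discard these events.

At least $2k$ of the $5k$ neighbors are then unspoiled at the end. Each of them gives a branch. The anchors of these branches are unexplored and have exactly one explored neighbor.

\emph{Step 2: the rest of the graph.} Let $X$ be the set of explored vertices and $U$ the set of the other seen vertices. Let $\G'$ be the graph induced on $[N]\setminus X$, and $G'$ the resolvent at $z$ of the Laplacian of $\G'$. Given the exploration, $\G'$ is an Erd\H{o}s-R\'enyi graph, whose law is unchanged by an independent uniform relabeling. We may therefore sample $\G'$ first, and then place the vertices of $U$ in it uniformly at random without repetition. By \eqref{eq:stable} we only need to consider graphs $\G'$ with $\Phi(\G')\le2\delta^4$.

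For a set $Q$ of at most $R/\delta$ vertices of $\G'$, let $V(Q)=\Span\{G'_a:a\in Q\}$, and let $\Pi_Q$ be the orthogonal projection onto $V(Q)$. We define three sets of vertices of $\G'$. The first is
\[
\Bad_1=\{a:|G'_{aa}|>3/\Delta\text{ or }\im G'_{aa}>\delta\}.
\]
The eigenvalues farther than $\Delta/2$ from $E$ contribute at most $2/\Delta$ to $|G'_{aa}|$ and at most $4\eta/\Delta^2$ to $\im G'_{aa}$. The contributions of the other eigenvalues, summed in absolute value over $a$, are at most $N\Phi(\G')$. Thus $|\Bad_1|\le4\delta^3N$. The second set is
\[
\Bad_2(Q)=\{a:\|\Pi_Q1_a\|^2>\delta^{-4}/N\}.
\]
Taking the trace of $\Pi_Q$ gives $|\Bad_2(Q)|\le R\delta^3N$. The third set depends on a subspace $V_0$:
\[
\Bad_3(Q)=\{a:\dist(G'_a,V_0+V(Q))\le\tau<\dist(G'_a,V_0)\}.
\]
To choose $V_0$, start from $\{0\}$, and replace $V_0$ by $V_0+V(Q)$ as long as some $Q$ has $|\Bad_3(Q)|>\delta^2N/2$. Each replacement brings more than $\delta^2N/2$ new vectors $G'_a$ within distance $\tau$ of $V_0$. The procedure therefore ends, with $\dim V_0\le2R\delta^{-3}$. It is carried out before $U$ is placed.

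The union $\Bad(Q)$ of the three sets increases with $Q$ and has size at most $\delta^2N$. Call $a\in U$ \emph{good} if $a\notin\Bad(U\setminus\{a\})$. By Lemma \ref{lem:sampling}, with very high probability fewer than $k$ vertices of $U$ are not good. So one of the unspoiled branches, say $T$, has only good anchors.

\emph{Step 3: a boundary condition.} On $\G'$, the equation $(L-z)\psi=0$ gives
\begin{equation}\label{eq:expand}
\psi|_{\G'}=\sum_{a\in U}\zeta_aG'_a,\qquad\zeta_a=\sum_{v\in X,\,v\sim a}(\psi(v)-\psi(a)).
\end{equation}
Let $a\in U$ be good, with a single explored neighbor $v$. The vector $\psi|_{\G'}-\zeta_aG'_a$ belongs to $V(U\setminus\{a\})$, and $\|G'_a\|^2\le\delta/\eta\le\delta^{11}N$. Hence
\[
|\psi(a)-\zeta_aG'_{aa}|\le\delta^{-2}N^{-1/2}\bigl(\|\psi\|+|\zeta_a|\,\|G'_a\|\bigr)\le\delta\sigma+\delta|\zeta_a| .
\]
We can thus write $\psi(a)=g_a\zeta_a+e$ with $|g_a-G'_{aa}|\le\delta$ and $|e|\le\delta\sigma$. Inserting $\zeta_a=\psi(v)-\psi(a)$ and setting $\beta_a=g_a/(1+g_a)$, we get
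\begin{equation}\label{eq:robin}
\psi(a)=\beta_a\psi(v)+e_a,\qquad|\beta_a|\le4/\Delta,\qquad|\im\beta_a|\le4\delta,\qquad|e_a|\le2\delta\sigma .
\end{equation}
This applies with $v=y$ to all but $5k+2k+k$ neighbors of $y$, which proves item \ref{it:b2}.

\emph{Step 4: propagation in $T$.} Denote the predecessor of $v\in T$ by $v^-$. We solve the equation $(D_v-z)\psi(v)=\psi(v^-)+\sum_x\psi(x)$, where $x$ runs over the children of $v$, starting from the deepest vertices. This gives
\[
\psi(v)=\beta_v\psi(v^-)+e_v,\qquad\beta_v=\Bigl(D_v-z-\sum_x\beta_x\Bigr)^{-1},\qquad e_v=\beta_v\sum_xe_x .
\]
There are at most $2d$ children, of which at most two are not anchors. Also $|D_v-E|\ge(1-\epsilon^2)\Delta$ and $d/\Delta^2\le C/\ell$. By induction from \eqref{eq:robin},
\[
|\beta_v|\le2/\Delta,\qquad|\im\beta_v|\le9d\delta|\beta_v|^2\le4\delta,\qquad|e_v|\le d\delta\sigma .
\]
Moreover $\beta_v(D_v-E)=1+O(1/\ell)$, and this number has argument $O(d\delta)$. Going down from $\psi(y)=1$ we find $|\psi(v)-\prod_{x\le v}\beta_x|\le2d\delta\sigma$. The product has at most $2\ell$ factors, so its ratio to $w_v$ has modulus in $[c,C]$ and argument $o(1)$. Let $\omega_v$ have the modulus of the product and the sign of $w_v$. Then \eqref{eq:regular} holds, the bound on the anchors coming from \eqref{eq:robin}. This proves item \ref{it:b1}.

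\emph{Step 5: rich graphs.} Let $\mathcal F=\{a:\dist(G'_a,V_0)>\tau\}$. If $|\mathcal F|\ge N/(2d^4)$, then $M^2$ given vertices of $U$ all miss $\mathcal F$ with probability at most $\exp(-M^2/(2d^4))$. So with very high probability, either $|\mathcal F|<N/(2d^4)$, or every unspoiled branch has a vertex of depth $h_0$ with an anchor in $\mathcal F$.

Extend $G'_a$ by zero on $X$. Then $(L-z)G'_a-1_a$ is supported on $X\cup U$, so $G'_a-G_a$ lies in $V_1=\Span\{G_x:x\in X\cup U\}$. If $\G$ is $\tau$-rich, the definition applied to $V_0+V_1$ gives $|\mathcal F|\ge N/(2d^4)$. Hence some $v\in T$ of depth $h_0$ has an anchor $a\in\mathcal F$. Since $a$ is good, $\dist(G'_a,V(U\setminus\{a\}))>\tau$. By \eqref{eq:expand}, \eqref{eq:regular} and \eqref{eq:w},
\[
\|\psi\|\ge\tau|\zeta_a|\ge\tau(|\omega_v|/2-2\sigma)\ge\tau(3\delta-2\sigma).
\]
If $\sigma\le\delta$ this is at least $\delta\tau$. Otherwise $\|\psi\|\ge\delta^4\sqrt N$ by the definition of $\sigma$.
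\end{proof}

\section{Spectral averaging, proof of Theorem \ref{thm:wegner}}\label{sec:avg}

We now show that a resonance at $y\in\cV$ is as rare as it would be for a potential with a bounded density. The estimate has to carry a weight that depends on the rest of the graph, and the next definition describes the weights that we allow.

\begin{defn}\label{def:mod}
A \emph{modification of $\G$ at $y$} consists of a graph $\tilde\G$ on $[N]$ and a set $Z\ni y$ with $|Z|\le R$, such that:
\begin{enumerate}
\item $\G$ and $\tilde\G$ differ only in edges with both endpoints in $Z$;
\item $\cV\setminus\{y\}\subset\tilde\cW$, where a tilde refers to objects defined from $\tilde\G$;
\item $|G_{vy}|\le2(1+|G_{yy}|)$ for all $v\in Z$.
\end{enumerate}
A \emph{weight} is a function $F(\G,v)\ge0$ of a graph and a vertex that is invariant under relabeling. We write $\E F=\E F(\G,1)$ and
\[
F^\flat_y=\min_{(\tilde\G,Z)}\ \sum_{v\in Z}F(\tilde\G,v),
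\]
where the minimum is over all modifications of $\G$ at $y$, and $\min\emptyset=\infty$.
\end{defn}

\begin{prop}\label{prop:avg}
For $z$ as in \eqref{eq:eta} there is an event $\Omega\subset\Xi$ of very high probability such that for every vertex $y$, every weight $F$ and $1\le p\le2$,
\[
\E\bigl[(1+|G_{yy}|)^pF^\flat_y\,;\ y\in\cV,\ \Phi\le\delta^4,\ \Omega\bigr]\prec e^{-I}\eta^{1-p}\,\E F .
\]
\end{prop}

\begin{proof}
Let $\Omega$ be the intersection of $\Xi$ with the events of Proposition \ref{prop:branch} for all $y$, say with $\tau=1$. Let $\mathcal A$ be the event that $\Xi$ holds, $y\in\cV$, and item \ref{it:b2} of that proposition holds. It is enough to bound
\begin{equation}\label{eq:target}
\E\bigl[(1+|G_{yy}|)^pF_y^\flat\,1_{\mathcal A}\cdot\#\{\text{regular branches at }y\}\bigr].
\end{equation}

\emph{Step 1: planting the branch.} Fix a copy $T$ of $\T$ in $[N]\setminus\{y\}$ and join its root to $y$. Let $c_v$ be the number of successors of $v\in T$. In the \emph{planted model}, the edges inside $[N]\setminus T$ are present independently with probability $d/N$. Each $v\in T$ is joined to the first $n_v$ terms of a sequence $a_{v,1},a_{v,2},\dots$ of uniform vertices of $[N]\setminus T$, where $n_v+c_v$ is Poisson with mean $d$. All these choices are independent. We say that $T$ is a branch if $|n_v+c_v+1-d|\le\epsilon^2\Delta$ for all $v$, and the anchors so chosen are distinct and different from $y$.

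In the original model there are at most $N^{|\T|}$ positions for a branch. For a given position and given sets of $n_v$ anchors, the edges meeting $T$ are as prescribed with probability at most $2(d/N)^{|\T|}\prod_v(d/N)^{n_v}e^{-d}$. The orderings select the prescribed successors with probability $\prod_vn_v!/(n_v+c_v)!$. Each set of anchors corresponds to $n_v!$ sequences, and $\sum_vc_v=|\T|-1$. After summing over the positions by symmetry, a family of sequences of anchors thus has total weight at most
\[
2d\prod_{v\in T}\frac{e^{-d}d^{n_v+c_v}}{(n_v+c_v)!}\,N^{-n_v}.
\]
Therefore \eqref{eq:target} is at most $2d$ times the planted expectation
\begin{equation}\label{eq:planted}
\E\bigl[(1+|G_{yy}|)^pF_y^\flat\,;\ \mathcal A,\ T\text{ is a regular branch}\bigr].
\end{equation}
We work in the planted model for the rest of the proof.

\emph{Step 2: the digits.} Write $n_v=2n'_v+\xi_v$ with $\xi_v\in\{0,1\}$, and put $a^*_v=a_{v,2n'_v+1}$. The bit $\xi_v$ decides whether the edge $\{v,a_v^*\}$ is added. Let $\mathcal G$ be the $\sigma$-algebra generated by the graph on $[N]\setminus T$, the sequences $(a_{v,j})$ and the $n'_v$. Let $\mathcal B$ be the event that $T$ is a regular branch and $|\psi(a_v^*)|\le\sigma$ whenever $\xi_v=0$. We claim that
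\begin{equation}\label{eq:digits}
\P\bigl(\mathcal B,\ |G_{yy}|\ge1/r\mid\mathcal G\bigr)\prec r\qquad\text{for all }r\ge\eta .
\end{equation}

We may assume that $T$ is a branch for some choice of the bits. Then, given $\mathcal G$, the bits are independent with means in $[1/3,2/3]$. Let $\bar w_v$ be the value of $w_v$ when all bits vanish. Since $\Delta\ge c\ell$, we have $c\le w_v/\bar w_v\le C$ for every choice of the bits.

Consider two choices $\xi,\hat\xi$ that both realize the event in \eqref{eq:digits}, and mark the objects attached to the second one with a hat. We have $(L-z)\psi=G_{yy}^{-1}1_y$ and $\psi(y)=1$, and the same for $\hat\psi$. As the Laplacians are symmetric,
\begin{equation}\label{eq:identity}
G_{yy}^{-1}-\hat G_{yy}^{-1}=\hat\psi^{\,\mathsf T}(L-\hat L)\psi=\sum_{v\in T}(\xi_v-\hat\xi_v)\,q_v,\qquad q_v=(\psi(v)-\psi(a_v^*))(\hat\psi(v)-\hat\psi(a^*_v)).
\end{equation}
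The left-hand side has modulus at most $2r$. By \eqref{eq:sigma} we have $\sigma,\hat\sigma\le\delta^2\sqrt r$. So \eqref{eq:regular} and the definition of $\mathcal B$ give
\begin{equation}\label{eq:q}
c\Lambda^{-2}\bar w_v^2\le\re q_v\le C\Lambda^2\bar w_v^2\qquad\text{whenever }\bar w_v^2\ge r .
\end{equation}

Put $r_j=(d^6M)^jr$. If $r_1>\delta$, then \eqref{eq:digits} is trivial. Otherwise let $j_*$ be the largest $j$ with $r_j\le\delta$. Then $j_*\le\log N/\log M\le\ell^{2/3+o(1)}$. For $1\le j\le j_*$, let $T_j$ consist of the first vertex with $\bar w_v^2\le r_j$ on each of the $M^2$ lines. By \eqref{eq:w} and the bound before it, $|T_j|=M^2$ and $r_j/d^3\le\bar w_v^2\le r_j$ on $T_j$. In particular the sets $T_j$ are disjoint.

A bit with mean in $[1/3,2/3]$ can be generated by using a fair coin with probability $2/3$, and another independent bit otherwise. Let $m_j$ be the number of fair coins in $T_j$. We generate these coins by ordering them uniformly at random and setting the first $s_j$ equal to one, where $s_j$ is binomial with parameters $m_j$ and $1/2$. Outside an event of probability $1/N\le r$, we have
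\begin{equation}\label{eq:box}
m_j\ge M^2/2,\qquad|s_j-m_j/2|\le dM\qquad\text{for all }j.
\end{equation}
Condition on everything except the independent variables $s_1,\dots,s_{j_*}$.

At most one vector $s$ satisfying \eqref{eq:box} realizes the event in \eqref{eq:digits}. Indeed, suppose that $s\ne\hat s$ both do, and let $j$ be the largest index at which they differ. The nonzero differences $\xi_v-\hat\xi_v$ with $v\in T_j$ all have the same sign. By \eqref{eq:q}, the real part of the sum in \eqref{eq:identity} has modulus at least
\[
c\Lambda^{-2}d^{-3}r_j-C\Lambda^2dM\sum_{i<j}r_i\ \ge\ \bigl(c\Lambda^{-2}d^{-3}-C\Lambda^2d^{-5}\bigr)r_j\ >\ 2r,
\]
which is a contradiction. A single vector $s$ has probability at most $(2/M)^{j_*}$. Since $r_{j_*+1}>\delta$, this is at most $(2d^6)^{j_*+1}Mr/\delta\prec r$. We have proved \eqref{eq:digits}. Integrating it and using $|G_{yy}|\le1/\eta$, we get
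\begin{equation}\label{eq:integrated}
\E\bigl[(1+|G_{yy}|)^p1_{\mathcal B}\mid\mathcal G\bigr]\prec\eta^{1-p}.
\end{equation}

\emph{Step 3: modifications that do not depend on the bits.} List the neighbors of $y$ outside $T$ in a uniformly random order $a_1,\dots,a_n$, where $n=D_y-1$. For each $S\subset[n]$ with $|S|=8k$, we construct a graph $\tilde\G_S$ with fresh randomness as follows. Delete all edges that meet $T$, and the edges $\{y,a_i\}$ with $i\notin S$. Add each pair that meets $T$ and avoids $y$ independently with probability $d/N$. Then join $y$ to $\lfloor d\rfloor-8k$ further vertices, chosen uniformly outside $T$. Let $Z_S$ consist of $T\cup\{y\}$, the endpoints of the added edges, the $a_i$ with $i\notin S$, and the $a_{v,j}$ with $j\le2n'_v+1$. Set
\[
Y=\sum_S\sum_{v\in Z_S}F(\tilde\G_S,v)\,1\{v\text{ has degree at most $d^2$ in }\tilde\G_S\}.
\]
We add the fresh randomness to $\mathcal G$. Then $Y$ and $D_y$ are $\mathcal G$-measurable, and \eqref{eq:integrated} still holds.

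Fix $n$ with $y\in\cV$, and fix numbers $n'_v\le d$. Given these, $\tilde\G_S$ is an Erd\H{o}s-R\'enyi graph conditioned on $y$ having degree $\lfloor d\rfloor$ and no neighbor in $T$. That event has probability at least $1/d$. So each $v\in T\cup\{y\}$ contributes at most $d\,\E F$ to the expectation of the inner sum in $Y$. Its neighbors together contribute at most $d^3\E F$, because in the Erd\H{o}s-R\'enyi graph exchangeability gives
\[
\E\sum_{a\sim v}F(\G,a)1_{D_a\le d^2}=\E\bigl[D_1F(\G,1)1_{D_1\le d^2}\bigr].
\]
Each remaining element of $Z_S$ takes any given value with probability at most $2/N$ conditionally on $\tilde\G_S$, and so contributes at most $2d\,\E F$. There are at most $d^{16k}\prec1$ sets $S$. As in \eqref{eq:degree} we have $\P(y\in\cV)\prec e^{-I}$. Altogether
\begin{equation}\label{eq:Y}
\E\bigl[Y\,;\ y\in\cV,\ \max_vn'_v\le d\bigr]\prec e^{-I}\,\E F .
\end{equation}

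Now condition on the planted graph, on the $n_v$ and on the order $a_1,\dots,a_n$. Suppose that $\mathcal A$ holds and that $T$ is a regular branch. Choose $S$ containing every $i$ with $|\psi(a_i)|>1+\sigma$. The $a_v^*$ with $\xi_v=0$ and the added edges of $\tilde\G_S$ are still random. With conditional probability at least $1/2$, the following holds: the new degrees in $T$ are at most $2d$, and these $a_v^*$ and the endpoints of the added edges outside $T\cup\{y\}$ are all distinct and satisfy $|\psi|\le\sigma$. Here we use that $|\psi|>\sigma$ on at most $\delta^6N$ vertices.

In that case $\mathcal B$ holds, $|Z_S|\le R$, and $|\psi|\le1+\sigma$ on $Z_S$. By \eqref{eq:sigma} this gives the third condition of Definition \ref{def:mod}. The degrees outside $T\cup\{y\}$ change by at most $2$, and $T\cap\cV=\emptyset$, which gives the second condition. So $(\tilde\G_S,Z_S)$ is a modification. All its degrees are at most $d^2$, whence $F_y^\flat\le Y$.

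We conclude that \eqref{eq:planted} is at most $2\,\E[(1+|G_{yy}|)^p1_{\mathcal B}Y;\ y\in\cV,\ \max_vn'_v\le d]$. Conditioning on $\mathcal G$ and using \eqref{eq:integrated} and \eqref{eq:Y} finishes the proof.
\end{proof}

The weight allows us to remove the hypothesis on $\Phi$.

\begin{prop}\label{prop:dos}
For $z$ as in \eqref{eq:eta}, with very high probability $\Phi\le\delta^4$ and
\begin{equation}\label{eq:dos}
\cN(\eta)\le n_\eta:=\delta^{-1}+N\eta\,e^{-I+\epsilon\ell}.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:upper} and \eqref{eq:ward}, on $\Xi$ we have
\begin{equation}\label{eq:trace}
\cN(\eta)\le2\sum_{y\in\cV}P_{yy}\le4\eta\sum_{y\in\cV}|G_{yy}| .
\end{equation}
For integers $0\le j\le\log N$ consider the events
\[
\mathcal E_j=\bigl\{\cN(\eta)\ge n_\eta-2jR,\ \ \Phi\le\delta^4/2+2jR\delta^{10}\bigr\}.
\]
On $\mathcal E_j$ we have $\cN(\eta)\ge n_\eta/2$ and $\Phi\le\delta^4$. By \eqref{eq:stable}, every modification of a graph in $\mathcal E_j$ belongs to $\mathcal E_{j+1}$. So the weight $F=1_{\mathcal E_{j+1}}$ has $F_y^\flat\ge1$ on $\mathcal E_j$. Proposition \ref{prop:avg} with $p=1$ and \eqref{eq:trace} give $n_\eta\P(\mathcal E_j\cap\Omega)\prec N\eta e^{-I}\P(\mathcal E_{j+1})$, and hence
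\[
\P(\mathcal E_j)\le e^{-\epsilon\ell/2}\,\P(\mathcal E_{j+1})+\P(\Omega^c).
\]
By iteration the complement of $\mathcal E_0$ has very high probability. Thus, with very high probability, $\Phi\le\delta^4/2$ implies \eqref{eq:dos}.

We use this implication on $\Xi$ at all the scales $\eta'=2^i\eta\le\delta$, in decreasing order. Note that $n_{\eta'}\le\delta^5N\eta'$. By \eqref{eq:few}, $\cN(\eta')\le\delta^5N\eta'$ also holds for $\delta\le\eta'\le2\delta$. If \eqref{eq:dos} is known at all the scales above $\eta'$, a dyadic decomposition and \eqref{eq:few} show that at $E+i\eta'$
\[
\Phi\le e^{-c\ell}/\delta+C\delta^5\log N\le\delta^4/2 .
\]
So \eqref{eq:dos} holds at $\eta'$ as well, and the induction reaches $\eta$.
\end{proof}

From now on we include the conclusions of Proposition \ref{prop:dos} in $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:wegner}]
Combine \eqref{eq:trace} with Proposition \ref{prop:avg} for $p=1$ and $F=1$. The complement of $\Omega$ contributes at most $N\P(\Omega^c)$, which is negligible.
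\end{proof}

\section{Localization, proof of Proposition \ref{prop:loc}}\label{sec:loc}

In this section $p=p_+$, $I_0=I-\epsilon\ell$ and
\[
\eta=\max\bigl\{e^{I_0}/N,\ e^{-I_0/(p-1)}\bigr\}.
\]
This choice satisfies \eqref{eq:eta}, and $e^{-I}\eta^{1-p}\le e^{-\epsilon\ell}$. By \eqref{eq:theta} and $I\ge\kappa\ell$,
\begin{equation}\label{eq:choice}
N\eta\,e^{-I_0}=\max\bigl\{1,Ne^{-I_0/\theta_+}\bigr\}\le N^{\gamma+3\epsilon/\kappa}.
\end{equation}

\begin{lem}\label{lem:moment}
We have $\mu:=\E\|G_1|_\cW\|^p\le e^{-c\ell}$ and $\mu':=\E[\|G_1\|^p;\,1\in\cV]\prec e^{-I}\eta^{1-p}$.
\end{lem}

\begin{proof}
Both random variables are at most $\eta^{-p}\le N^2$, so the complement of $\Omega$ is negligible.

Let $\phi$ have independent standard complex Gaussian entries on $\cW$ and vanish elsewhere. Then $(G\phi)(x)$ is a complex Gaussian variable of variance $\|G_x|_\cW\|^2$. Apply \eqref{eq:lp} to $f=G\phi$, take the $p$-th power and average over $\phi$. On $\Xi$ this gives
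\[
\sum_x\|G_x|_\cW\|^p\prec|\cW|+\sum_{y\in\cV}\|G_y\|^p .
\]
Hence $\mu\prec e^{-c\ell}+\mu'$.

Next let $(\tilde\G,Z)$ be a modification at $y$. The vector $\zeta=(\tilde L-z)G_y=1_y+(\tilde L-L)G_y$ is supported on $Z$, and its entries are at most $CR(1+|G_{yy}|)$ in modulus. Since $G_y=\sum_{v\in Z}\zeta(v)\tilde G_v$ and $\cV\setminus\{y\}\subset\tilde\cW$,
\[
\|G_y|_{\cV\setminus\{y\}}\|\prec(1+|G_{yy}|)\sum_{v\in Z}\|\tilde G_v|_{\tilde\cW}\| .
\]
By \eqref{eq:l2} we have $\|G_y\|\le2\|G_y|_\cV\|+1$. Therefore $\|G_y\|^p\prec(1+|G_{yy}|)^pF_y^\flat$ on $\Xi$, for the weight $F(\G,v)=1+\|G_v|_\cW\|^p$. Proposition \ref{prop:avg} yields
\[
\mu'\prec e^{-I}\eta^{1-p}(1+\mu)\le e^{-\epsilon\ell}(1+\mu).
\]
The two inequalities give $\mu\le e^{-c\ell}(1+\mu)$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
We work on $\Omega$. Sums over $u$ run over the vectors of an orthonormal eigenbasis whose eigenvalue lies in $[E-\eta,E+\eta]$. All the upper bounds below are independent of the basis.

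Let $\cS=\{y\in\cV:P_{yy}\ge N^{-\epsilon}\}$. By \eqref{eq:dos} and \eqref{eq:choice}, $|\cS|\le N^\epsilon\cN(\eta)\le N^{\gamma+\kappa}$. By \eqref{eq:ward} we have $P_{yy}\le2\eta^2\|G_y\|^2$, so
\[
\sum_u\|u|_{\cV\setminus\cS}\|^2=\sum_{y\in\cV\setminus\cS}P_{yy}\le N^{-\epsilon(1-p/2)}\sum_{y\in\cV}P_{yy}^{p/2}\le2N^{-c}\eta^p\sum_{y\in\cV}\|G_y\|^p .
\]
Here we used $p\le2-c$. By Lemma \ref{lem:moment} the right-hand side has expectation $\prec N^{-c}N\eta e^{-I}$. The same bound follows for the expected number of $u$ with $\|u|_{\cV\setminus\cS}\|>\ell^{-1/5}$. All other $u$ satisfy \eqref{eq:supp} by Proposition \ref{prop:upper}. So \eqref{eq:supp} is typical.

Suppose now that $I\ge(1+\kappa)J$. Then $\theta_+\log N\le I_0$ by \eqref{eq:theta} and the choice of $\epsilon$. Thus $N\eta e^{-I}=e^{-\epsilon\ell}$, that is, $\eta$ is below the level spacing. For $y\in\cV$ and a modification $(\tilde\G,Z)$ at $y$, write
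\[
u=\tilde G(L-z)u+\tilde G(\tilde L-L)u .
\]
We have $\|(L-z)u\|\le2\eta$. The vector $(\tilde L-L)u$ is supported on $Z$, with entries at most $2R$ in modulus. Hence
\[
\|u|_{\cV\setminus\{y\}}\|\le2R\,F_y^\flat,\qquad\text{where now }F(\G,v)=\eta\|G\|+\|G_v|_\cW\| .
\]
We always have $\eta\|G\|\le1$, and $\eta\|G\|\le e^{-\epsilon\ell/2}$ unless $\cN(e^{\epsilon\ell/2}\eta)\ge1$. By Theorem \ref{thm:wegner} the latter event has probability $\prec e^{-\epsilon\ell/2}$. With Lemma \ref{lem:moment} we get $\E F\le e^{-c\ell}$. Put $e(u)=\min_{y\in\cV}\|u|_{\cV\setminus\{y\}}\|$. As $\|u|_\cV\|^2\ge1/2$,
\[
\sum_ue(u)\le2\sum_u\sum_{y\in\cV}|u(y)|^2\,\|u|_{\cV\setminus\{y\}}\|\le8R\eta\sum_{y\in\cV}|G_{yy}|F_y^\flat .
\]
By Proposition \ref{prop:avg} the expectation of the right-hand side on $\Omega$ is at most $N\eta e^{-I-2c\ell}$ for some $c>0$. So the property $e(u)\le e^{-c\ell}$ is typical.

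It remains to deduce \eqref{eq:loc}. Let $y$ attain the minimum in $e(u)$ and let $\lambda$ be the eigenvalue of $u$. Put $t_r=\|u|_{B_r(y)^c}\|$ and $t_{-1}=1$. For $r\le\ell/2$ we have $|B_{r+1}(y)|\le N^{2/3}$. By item \ref{it:deg} of Proposition \ref{prop:Xi}, the block of $A$ between the spheres of radii $r$ and $r+1$ then has norm at most $2\Lambda\sqrt d$. So $f=u|_{B_r(y)^c}$ satisfies $\|(L-\lambda)f\|\le2\Lambda\sqrt d\,t_{r-1}$. Now \eqref{eq:l2} gives $t_r\le2e(u)+\ell^{-1/5}t_{r-1}$, and therefore $t_r\le\ell^{-(r+1)/5}+4e(u)$ for $r\le\ell/2$. Since $t_r$ is nonincreasing, \eqref{eq:loc} holds for all $r$ with a smaller $c$.
\end{proof}

\section{Delocalization, proof of Proposition \ref{prop:deloc}}\label{sec:deloc}

If $J\le I$, then $\gamma=0$ and there is nothing to prove. Suppose $J>I$, and let $p=p_-$, $\theta=\theta_-$ and
\[
\eta=e^{I+\epsilon\ell}/N .
\]
By \eqref{eq:theta} we have $\eta\le N^{-1/2-c}$, and \eqref{eq:eta} holds. We prove that every eigenvector is delocalized in an interval of this size that contains enough eigenvalues.

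\begin{prop}\label{prop:all}
With very high probability, if $\cN(\eta)>\delta^{-5}$ then $\max_yP_{yy}\le N^{-\gamma+\kappa}$.
\end{prop}

\begin{proof}
We work on $\Omega$, and we assume that Proposition \ref{prop:branch} holds for all $y$ and all powers of two $\tau\in[1,N]$. Let $m=\max_yP_{yy}^{1/2}$. This is the largest value of $\|u\|_\infty$ over the complex unit vectors $u$ in the range of $P$, so $N^{-1/2}\le m\le1$.

For such a vector, $1\le m^{2-p}\|u\|_p^p$, that is, $\|u\|_p\ge m^{1-2/p}\ge1$. Also $\|(L-E)u\|_p\le\sqrt N\eta\le1/2$. Proposition \ref{prop:lower} gives
\begin{equation}\label{eq:typical}
u^*\ge\frac{m^{1-2/p}}{2d^2N^{1/p}} .
\end{equation}

Let $V$ be a subspace of dimension at most $\delta^{-5}$. As $\cN(\eta)>\delta^{-5}$, the range of $P$ contains a unit vector $\phi$ with $\phi^{\mathsf T}f=0$ for all $f\in V$. Then $\dist(G_a,V)\ge|(G\phi)(a)|$ for every $a$. The vector $G\phi$ lies in the range of $P$ and has norm at least $1/(2\eta)$. Applying \eqref{eq:typical} to its normalization, we see that $\G$ is $\tau$-rich for
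\[
\tau=\frac{m^{1-2/p}}{5d^2\eta N^{1/p}} ,
\]
and hence for all smaller values.

Choose a unit vector $u$ in the range of $P$ and a vertex $y$ with $|u(y)|=m$. The coordinate $y$ of $(L-E)u$ gives $|E-D_y|m\le D_ym+\eta$. Since $\eta\le m$, this forces $D_y\ge E/3$. By item \ref{it:b3} of Proposition \ref{prop:branch}, the vector $\psi=G_y/G_{yy}$ satisfies $\|\psi\|\ge\frac12\delta^4\min\{\tau,\sqrt N\}$. (For $\tau<1$ this is trivial, because $\|\psi\|\ge1$.) By \eqref{eq:ward} and \eqref{eq:sigma}, $m^2=P_{yy}\le2\eta|G_{yy}|\le2\|\psi\|^{-2}$. We arrive at the self-consistent inequality
\[
m\prec\max\bigl\{N^{-1/2},\ \eta N^{1/p}m^{2/p-1}\bigr\}.
\]
If the first term is the larger one, we are done. Otherwise $m^{2\theta}\prec N\eta\,N^{-\theta}$, and so $(Nm^2)^\theta\le e^{I+2\epsilon\ell}$. By \eqref{eq:theta} and $J>I\ge\kappa\ell$,
\[
\frac{\log(Nm^2)}{\log N}\le\frac{I+2\epsilon\ell}{J-\epsilon\ell}\le\frac IJ+\frac{4\epsilon}\kappa\le1-\gamma+\kappa .\qedhere
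\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deloc}]
On the event of Proposition \ref{prop:all}, either $\cN(\eta)\le\delta^{-5}$ or every eigenvector with eigenvalue in $[E-\eta,E+\eta]$ satisfies \eqref{eq:sup}. In both cases $\cN_{\rm fail}(\eta)\le\delta^{-5}\prec1=N\eta\,e^{-I-\epsilon\ell}$.
\end{proof}

\section{Outlook}

The statements in this section are heuristic.

\subsection{Exceptional eigenvectors and fluctuations}

We do not expect that the exceptional eigenvectors can be removed from Theorem \ref{thm:1}. In the localized phase a few pairs of vertices should still hybridize. For $d\asymp\ell$ the density of states should consist of narrow peaks, one for each value of the degree. The rare eigenvalues between the peaks are then more widely spaced, and may be localized even where $\gamma>0$. It is also natural to expect Poisson statistics for $I>J$ and GOE statistics for $I<J$, as seen from a typical eigenvalue of the window. Our results do not address these statistics.

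\subsection{Bounded degree}

When $d$ decreases, the lower mobility edge moves towards the bottom of the spectrum, where the role of the vertices of $\cV$ is taken over by attached trees as in \cite{DR}. For fixed $d$, a line of length $t$ has energy of order $t^{-2}$ and density $e^{-\Theta(t)}$, so $I(E)$ should be replaced by a multiple of $E^{-1/2}$. On the other hand $J(E)\asymp E\log N$ for small $E$. Equating the two suggests the following.

\begin{conjecture}
For fixed $d>1$ there is $x_d>0$ such that almost all eigenvectors of the giant component with eigenvalue close to $x(\log N)^{-2/3}$ are localized if $x<x_d$, and have fractal dimension $1-(x_d/x)^{3/2}$ if $x>x_d$.
\end{conjecture}

\section{Appendix}

The first lemma is a case of \cite[Corollary 3.12 and Remark 3.13]{BvH}.

\begin{lem}\label{lem:norm}
There is a universal constant $K$ with the following property. Let $H$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent, centered and bounded by $1$, with $\sum_y\E H_{xy}^2\le d$ for all $x$. Then $\P(\|H\|\ge K\sqrt d+t)\le Ne^{-t^2/K}$ for all $t\ge0$.
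\end{lem}

\begin{lem}\label{lem:sampling}
Let $\mathcal Y$ be a finite set with $|\mathcal Y|\ge N/2$. For each $Q\subset\mathcal Y$ with $|Q|\le R/\delta$, let $\Bad(Q)\subset\mathcal Y$ have size at most $\delta^2N$, and suppose that $\Bad(Q)$ increases with $Q$. Let $U$ be a uniformly random subset of $\mathcal Y$ of a given size at most $R$. Then the probability that at least $k$ elements $a\in U$ satisfy $a\in\Bad(U\setminus\{a\})$ is at most $2(2\delta)^k$.
\end{lem}

\begin{proof}
Add uniformly random elements to $U$ to obtain a set $U'$ of size $\lfloor R/\delta\rfloor$, and put $Q=\{a\in U':a\in\Bad(U'\setminus\{a\})\}$. Given $U$ and all other added elements, an added element belongs to $Q$ with probability at most $3\delta^2$. So for every $U$, we have $Q\subset U$ with conditional probability at least $1-3R\delta\ge1/2$. On the event of the lemma $|Q|\ge k$, by monotonicity. Its probability is therefore at most $2\,\P(|Q|\ge k,\ Q\subset U)$. Given $U'$, the set $Q$ is fixed and $U$ is a uniform subset of $U'$ of the given size. If $|Q|\ge k$, then $U$ contains $Q$ with conditional probability at most $(|U|/|U'|)^k\le(2\delta)^k$.
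\end{proof}

\begin{thebibliography}{BCHHK26}

\bibitem[ADK21]{ADK1} J. Alt, R. Ducatez and A. Knowles. Delocalization transition for critical Erd\H{o}s-R\'enyi graphs. \emph{Comm. Math. Phys.} 388 (2021), 507--579.

\bibitem[ADK23]{ADK2} J. Alt, R. Ducatez and A. Knowles. Localized phase for the Erd\H{o}s-R\'enyi graph. arXiv:2305.16294.

\bibitem[AGKW09]{AGKW} M. Aizenman, F. Germinet, A. Klein and S. Warzel. On Bernoulli decompositions for random variables, concentration bounds, and spectral localization. \emph{Probab. Theory Related Fields} 143 (2009), 219--238.

\bibitem[AGR14]{AGR} Z. Allen-Zhu, R. Gelashvili and I. Razenshteyn. Restricted isometry property for general $p$-norms. arXiv:1407.2178.

\bibitem[AM93]{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem[AW13]{AW} M. Aizenman and S. Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15 (2013), 1167--1222.

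\bibitem[BCHHK26]{BCHHK} P. Bourgade, G. Cipolloni, J. Henheik, J. Huang and A. Knowles. Bulk universality for Erd\H{o}s-R\'enyi graphs with diverging mean degree. arXiv:2612.28928.

\bibitem[BGIKS08]{BGIKS} R. Berinde, A. C. Gilbert, P. Indyk, H. Karloff and M. J. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. arXiv:0804.4666.

\bibitem[BK05]{BK} J. Bourgain and C. Kenig. On localization in the continuous Anderson-Bernoulli model in higher dimension. \emph{Invent. Math.} 161 (2005), 389--426.

\bibitem[BvH16]{BvH} A. S. Bandeira and R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44 (2016), 2479--2506.

\bibitem[DR23]{DR} R. Ducatez and R. Rivier. Spectral gap and embedded trees for the Laplacian of the Erd\H{o}s-R\'enyi graph. arXiv:2309.17292.

\bibitem[GMM21]{GMM} V. Guruswami, P. Manohar and J. Mosheiff. $\ell_p$-spread and restricted isometry properties of sparse random matrices. arXiv:2108.13578.

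\bibitem[HL20]{HL} J. Huang and B. Landon. Spectral statistics of sparse Erd\H{o}s-R\'enyi graph Laplacians. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020), 120--154.

\bibitem[Imb21]{Imb} J. Z. Imbrie. Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder. \emph{Rev. Math. Phys.} 33 (2021).

\bibitem[KKCA15]{KKCA} V. E. Kravtsov, I. M. Khaymovich, E. Cuevas and M. Amini. A random matrix model with localization and ergodic transitions. \emph{New J. Phys.} 17 (2015), 122002.

\bibitem[LL26]{LL} S. Liu and P. Lopatto. Mobility edge for the Anderson model on random regular graphs. arXiv:2603.14230.

\bibitem[Riv23]{Riv} R. Rivier. \emph{The Laplacian of the Erd\H{o}s-R\'enyi graph}. PhD thesis, Universit\'e de Gen\`eve, 2023.

\bibitem[SW19]{SW} P. von Soosten and S. Warzel. Non-ergodic delocalization in the Rosenzweig-Porter model. \emph{Lett. Math. Phys.} 109 (2019), 905--922.

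\bibitem[Tar21]{Tar} M. Tarzia. Fully localized and partially delocalized states in the tails of Erd\H{o}s-R\'enyi graphs in the critical regime. arXiv:2112.11560.

\end{thebibliography}

\end{document}
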